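\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\allowdisplaybreaks

\begin{document}

\title[The operator product expansion of $\Phi^4_3$]{An integration by parts approach to the operator product expansion of $\Phi^4_3$: composite fields and short distance asymptotics}
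\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wilson's operator product expansion for the $\Phi^4_3$ model on $\R^3$, to all orders and for every coupling and mass. We apply the Dyson--Schwinger equations along a stochastic heat flow and control the remainder at each scale by a priori moment bounds. This constructs composite fields of arbitrary dimension and shows that their products have complete short distance expansions. The coefficients do not depend on the state, and at each order they are polynomials in the parameters of the model.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In physics, the short distance structure of a quantum field theory is described by Wilson's operator product expansion (OPE) \cite{Wil69}. Inside any correlation function, a product of local fields at nearby points is replaced by a sum of single local fields with singular numerical coefficients. Applications such as the sum rules of \cite{SVZ79} rest on a strong form of this hypothesis: the coefficients should be computable in perturbation theory, even when the theory is strongly coupled at large distances. The goal of this paper is to prove this strong form for the $\Phi^4$ model in three dimensions, formally
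\[
\dif\nu\propto\exp\Big(-\int_{\R^3}\Big[\frac12|\nabla\Phi|^2+\frac{m^2}2\Phi^2+\frac\lambda4\Phi^4\Big]\dif x\Big)\dif\Phi,\qquad \lambda>0,\quad m^2\in\R .
\]

The free field illustrates what is being asked. For $\lambda=0$ and $m>0$,
\[
\langle\Phi(x)\Phi(0)\rangle=\frac{e^{-m|x|}}{4\pi|x|}
=\frac{\cosh(m|x|)}{4\pi|x|}+\frac{\sinh(m|x|)}{m|x|}\cdot\Big(-\frac m{4\pi}\Big).
\]
The two functions of $x$ on the right are power series in the parameter $m^2$. The number $-m/4\pi$ is not, and it is the expectation of the renormalized square of the field. For $\lambda>0$ such a separation is far from evident. The expansion around the massless free field is infrared divergent, the theory has a phase transition, and in general the measure has no small parameter.

At each fixed order of perturbation theory the OPE is well understood. It was established by Zimmermann \cite{Zim73}, and through flow equations by Keller and Kopper \cite{KK92,KK93}. Hollands and Kopper \cite{HK12} proved its convergence at each loop order. Bostelmann \cite{Bos05} derived the OPE from a phase space condition, and Abdesselam \cite{Abd20} took it as a hypothesis for constructing products of random distributions. See \cite{HW23} for a survey. Much less is known for interacting measures that are not conformally invariant. In two dimensions, Schrader \cite{Sch74} studied local operator products in $P(\Phi)_2$, and Iagolnitzer and Magnen \cite{IM88} obtained the first orders of the expansion in the weakly coupled Gross--Neveu model.

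The $\Phi^4_3$ measure itself has been constructed by many methods, see \cite{GJ73,FO76,MS76,BFS83,BG20,GH21} and more recently \cite{DHYZ25}. Its renormalized square and cube, and the field equation, were treated in \cite{FR77,GH21}. The leading short distance behavior of its correlations was studied in \cite{BFS83,BDH95}. Regularity structures \cite{Hai14} give a pathwise analogue of the OPE for the associated dynamics. As far as we know, neither composite fields of all dimensions nor the expansion to all orders have been obtained for this measure, at any positive coupling.

We follow the strategy that Shen, Zhu and Zhu \cite{SZZ21} used to show that perturbation theory is asymptotic for $\Phi^4_2$. They iterate the integration by parts (IBP) formula to produce finitely many terms and an exact remainder, and they bound the remainder by a priori estimates. This requires neither a cluster expansion nor uniqueness of the measure. In three dimensions the remainder obtained in this way contains singular products for which no a priori bound is available. We therefore integrate by parts one scale at a time. The remainder produced at scale $s$ involves only the field smoothed at that scale, and it can be made smaller than any power of $s$. To expand a product of fields at distance $r$, we stop at the scale $s=\sqrt r$. This scale is much larger than $r$ and yet tends to zero, so the behavior of the theory at large distances never has to be analyzed.

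Several tools come from elsewhere. The flow equation is Polchinski's \cite{Pol84}; see \cite{BBD24} for its probabilistic meaning. The formal construction of composite fields in Section~\ref{sec:ope} is a position space version of \cite{KK92,KK93}. Truncating the flow equation and studying an equation for the error is an idea of \cite{Duc21,GM24}. IBP was combined with the infrared bound in \cite{BFLLS80,GO23}, and the small time expansion of flowed fields appears in \cite{LW11}.

We start from the lattice $\Lambda_\eps=\eps\Z^3$, $0<\eps<1$. There $\int\dif x$ means $\eps^3\sum_x$, $\Delta$ is the nearest neighbor Laplacian, $\Phi(g)=\int g\Phi$, and $\delta/\delta\Phi(x)=\eps^{-3}\partial/\partial\Phi(x)$. Let $P_t=e^{t\Delta}$ have kernel $p_t$, and set
\[
C_t=\int_0^tp_\tau\dif\tau,\qquad a_t=\int_t^\infty p_\tau(0)\dif\tau,\qquad b_t=\int\big(C_1(x)^3-C_t(x)^3\big)\dif x .
\]
With the usual counterterms, the derivative of the potential is
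\[
V'(\Phi)=\lambda\Phi^3+(m^2-3\lambda a_0+6\lambda^2b_0)\Phi .
\]
A \emph{periodic state} $\nu_\eps$ is an infinite volume limit point of the measures proportional to $\exp(-\int[\frac12|\nabla\Phi|^2+V(\Phi)])\prod_x\dif\Phi(x)$ on tori with an even number of sites per side.

\begin{definition}\label{def:state}
A probability measure $\nu$ on $\mathcal S'(\R^3)$ is a \emph{$\Phi^4_3$ state} if, along a sequence $\eps\to0$, there are probability measures $\nu_\eps$ on $\R^{\Lambda_\eps}$ with the following properties.
\begin{enumerate}
\item[(i)] $\E[\delta F/\delta\Phi(x)]=\E[F\,(V'(\Phi)-\Delta\Phi)(x)]$ for all $x$ and all smooth functions $F$ of finitely many coordinates whose derivatives are polynomially bounded.
\item[(ii)] $\|\Phi(g)\|_{L^p(\nu_\eps)}\le N_p(\|g\|_{1}+\|g\|_{6/5})$ for all $p<\infty$ and all rapidly decreasing $g$, with $N_p$ independent of $\eps$.
\item[(iii)] For each $g\in\mathcal S(\R^3)$, the law of $\Phi(g)$ under $\nu_\eps$ converges to its law under $\nu$.
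\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:periodic}
For every $\lambda>0$ and $m^2\in\R$, periodic states exist and satisfy \textup{(i)} and \textup{(ii)}. They are tight as $\eps\to0$, and each accumulation point is a $\Phi^4_3$ state.
\end{proposition}

The existence of the limit is not new, see \cite{GH21}. We include a short proof because we need (ii) in this exact form. Conditioning a periodic state on a tail event whose probability stays bounded below preserves (i) and (ii). So the definition also covers symmetry breaking states.

A \emph{label} $\alpha=\{\gamma_1,\dots,\gamma_l\}$, $l\ge0$, is an unordered list of multi-indices. Its monomial and its dimension are
\[
\fm_\alpha(u)=\prod_{i=1}^l\partial^{\gamma_i}u(0),\qquad d(\alpha)=\frac l2+\sum_{i=1}^l|\gamma_i| .
\]
We write $\Phi$ for the label $\{0\}$. Given a state $\nu$, let $\varphi_t$ solve the stochastic heat equation
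\begin{equation}\label{eq:flow}
\dif\varphi_t=\Delta\varphi_t\dif t+P_{t/2}\dif W_t,\qquad\varphi_0=\Phi\sim\nu,
\end{equation}
where $W$ is an independent cylindrical Wiener process. The field $\varphi_t$ is smooth at scale $\sqrt t$. Our first main result constructs all composite fields as limits of polynomials in $\varphi_t$.

\begin{theorem}\label{th:fields}
For each label $\alpha$ there are polynomial functionals $[\alpha]^{(k)}_t(u)$, $k\ge0$, $t>0$, of a smooth function $u$. They do not depend on the state. Each is a linear combination of the monomials $\lambda^i(m^2)^j$ with $i+2j=k$, and $[\alpha]^{(0)}_t$ equals $\fm_\alpha$ plus terms of lower degree. For every $\Phi^4_3$ state and all distinct points $x_1,\dots,x_n$, the limit
\begin{equation}\label{eq:fields}
\Big\langle\prod_{i=1}^n[\alpha_i](x_i)\Big\rangle:=\lim_{t\to0}\E\prod_{i=1}^n\sum_{k\le M}[\alpha_i]^{(k)}_t\big(\varphi_t(x_i+\cdot)\big)
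\end{equation}
exists for all large $M$, does not depend on $M$, and is smooth in the points. When all labels equal $\Phi$, it coincides with the $n$-point function of $\nu$ away from the diagonals.
\end{theorem}

The second main result is the operator product expansion.

\begin{theorem}\label{th:ope}
Fix labels $\alpha_1,\dots,\alpha_n$ and let $d=\sum_id(\alpha_i)$. For each label $\beta$ and each $k\ge0$ there is a smooth function $\cC^{(k)}_\beta(X)$ of $n$ distinct points $X=(x_1,\dots,x_n)$ with the following properties.
\begin{enumerate}
\item[(a)] It does not depend on the state, and it is a linear combination of the monomials $\lambda^i(m^2)^j$ with $i+2j=k$.
\item[(b)] $\cC^{(k)}_\beta(rX)$ equals $r^{k+d(\beta)-d}$ times a polynomial in $\log r$.
\item[(c)] Let $\nu$ be any $\Phi^4_3$ state. Let $B=\prod_j[\alpha_j'](y_j)$ be a possibly empty product of composite fields at distinct points $y_j\ne0$. For every $D\in\frac12\Z$, $D\ge0$, there is $J$ such that, as $r\to0$,
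\begin{equation}\label{eq:ope}
\Big\langle\prod_{i=1}^n[\alpha_i](rx_i)\,B\Big\rangle=\sum_{k+d(\beta)\le D}\cC^{(k)}_\beta(rX)\,\big\langle[\beta](0)\,B\big\rangle+O\big(r^{D+\frac12-d}|\log r|^J\big).
\end{equation}
The bound is locally uniform in $X$ and in the points $y_j$.
\end{enumerate}
\end{theorem}

\begin{remark}
Taking $B=1$, every Schwinger function of $\Phi^4_3$ has a complete expansion in powers of $r$ and $\log r$ when its arguments are scaled to a point. The state enters only through the numbers $\langle[\beta](0)\rangle$. In particular the same coefficient functions govern the symmetric phase, the critical point and the broken phase.
\end{remark}

We prove that the series in \eqref{eq:ope} is asymptotic, for Euclidean correlations at distinct points. Whether it converges, and whether it can be continued to real time, are questions that we leave open.

\section{Uniform estimates via a stochastic heat flow}\label{sec:est}

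In this section we fix notation and bound the flow \eqref{eq:flow}. We treat the lattice and the continuum together, with $\eps=0$ standing for $\Lambda_0=\R^3$. The time $t$ ranges over $[0,1]$ on the lattice and over $(0,\infty)$ in the continuum. We always write
\[
s=\sqrt{t+\eps^2},\qquad\sigma=\sqrt{\tau+\eps^2},\qquad L(s)=1+|\log s| .
\]
The exponent $J$ of a logarithm may change from line to line. Implicit constants may depend on $\lambda$, $m^2$, the $N_p$, the orders and labels involved, and the number of points. They do not depend on $\eps$ or $t$.

On the lattice $\partial^\gamma$ denotes forward differences. Integration by parts in the Fourier integral gives, for all times and every $\gamma$ and $J$,
\begin{equation}\label{eq:heat}
|\partial^\gamma p_t(x)|\lesssim s^{-3-|\gamma|}(1+|x|/s)^{-J}.
\end{equation}
The same integral shows that for $t>0$ the lattice kernel at $x_\eps\to x$ converges to the continuum kernel at $x$. Integrating in time, and writing $b_t=3\int_t^1\!\int C_\tau^2p_\tau\dif x\dif\tau$, we get
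\begin{equation}\label{eq:C}
0\le C_t(x)\lesssim(|x|+\eps)^{-1}(1+|x|/s)^{-J},\qquad a_t\lesssim s^{-1},\qquad|b_t|\lesssim L(s).
\end{equation}

A \emph{test function} is a polynomially bounded function on $\Lambda_\eps$. For $\eps=0$ we require it to be smooth with polynomially bounded derivatives. For a finite set $X$ and $q\ge0$ put
\[
w_X(y)=1+\frac{\operatorname{dist}(y,X)}s,\qquad
\|u\|_{X,s,q}=\max_{|\gamma|\le\kappa}\ \sup_y\ s^{\frac12+|\gamma|}\,w_X(y)^{-q}\,|\partial^\gamma u(y)| .
\]
On the lattice $\kappa=1$. In the continuum $\kappa\ge1$ is an integer, taken as large as each argument requires.

A \emph{polynomial} is a finite sum $K(u)=\sum_nK_n(u,\dots,u)$ of symmetric multilinear forms on test functions such that, for some $\kappa$ and every $q$,
\[
\|K\|_{X,s,q}=\sum_n\sup\big\{|K_n(u_1,\dots,u_n)|:\ \|u_i\|_{X,s,q}\le1\big\}<\infty .
\]
We write $\|K\|_{X,s}\lesssim\theta$ if the degree of $K$ is bounded and, for some fixed $\kappa$, we have $\|K\|_{X,s,q}\le C_q\theta$ for every $q$. Thus $K$ depends mainly on the field within distance $s$ of $X$. A lattice polynomial has rapidly decreasing kernels. The elementary properties of these norms are collected in Appendix~\ref{app}.

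We use the a priori bound in a slightly more general form than (ii):
\begin{equation}\label{eq:apriori}
\|\Phi(g)\|_{L^p}\le N_p\big(s_0^{-1/2}\|g\|_1+\|g\|_{6/5}\big)\quad\text{for all }p<\infty,
\end{equation}
where $0<s_0\le1$. A state satisfies \eqref{eq:apriori} with $s_0=1$, on the lattice by definition and in the continuum by Fatou's lemma. For every $\eps\ge0$ the solution of \eqref{eq:flow} is
\[
\varphi_t=P_t\Phi+\eta_t,\qquad\eta_t=\int_0^tP_{t-\tau/2}\dif W_\tau ,
\]
where $\eta_t$ is Gaussian with covariance kernel $P_tC_t$.

\begin{lemma}\label{lem:field}
Assume \eqref{eq:apriori} and let $s\le s_0$. Then $\E\|\varphi_t\|_{X,s,4}^p\lesssim1$ for every $p$ and $\kappa$, uniformly in $s_0$ and in the position of $X$. Consequently, $\|K\|_{X,s}\lesssim\theta$ implies $\|K(\varphi_t)\|_{L^p}\lesssim\theta$.
\end{lemma}

\begin{proof}
Write $\varphi_t=P_{t/4}\psi$ with $\psi=P_{3t/4}\Phi+\int_0^tP_{3t/4-\tau/2}\dif W_\tau$. By \eqref{eq:heat}, $\|p_{3t/4}\|_{6/5}\lesssim s^{-1/2}$, and the stochastic integral has pointwise variance $\int_0^tp_{3t/2-\tau}(0)\dif\tau\lesssim s^{-1}$. Hence $\|\psi(z)\|_{L^p}\lesssim s^{-1/2}$ for all $z$. Using \eqref{eq:heat} again and $w_X(z)\le w_X(y)w_z(y)$,
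\[
\|\varphi_t\|_{X,s,4}\lesssim s^{1/2}\int s^{-3}w_X(z)^{-4}|\psi(z)|\dif z .
\]
Minkowski's inequality finishes the proof.
\end{proof}

\section{Integration by parts and the effective force}\label{sec:ibp}

The purpose of this section is to turn the lattice identity (i) into a closed equation for $\varphi_t$, up to an error of arbitrarily high order in $s$.

\subsection{Integration by parts at scale $s$}
Let $DK(u)[v]$ be the derivative of $K$ at $u$ in the direction $v$. For polynomials $K,K'$ and a family of polynomials $f(z)$, $z\in\Lambda_\eps$, define at time $t$
\begin{gather*}
\nabla_zK=DK[p_{t/2}(\cdot-z)],\qquad\cD K=\frac12\int\nabla_z\nabla_zK\dif z,\\
\Gamma(K,K')=\int\nabla_zK\,\nabla_zK'\dif z,\qquad\cB(K,f)=\int\nabla_zK\,(P_{t/2}f)(z)\dif z .
\end{gather*}
Then $\cD(KK')=K\cD K'+K'\cD K+\Gamma(K,K')$. Bounds on these operations are given in Lemma~\ref{lem:ops}. A \emph{cylinder function} is $G(u)=g(u(h_1),\dots,u(h_l))$, where the $h_i$ are rapidly decreasing and $g$ is bounded together with all its derivatives.

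\begin{lemma}\label{lem:ibp}
Let $\eps>0$ and assume \textup{(i)} and \eqref{eq:apriori}. Let $G$ be a cylinder function, $K$ a polynomial and $F=GK$, all evaluated at $\varphi_t$. For rapidly decreasing $h$,
\begin{align}
\E\big[F\,(V'(\Phi)-\Delta\Phi)(h)\big]&=\E\,DF[P_th],\label{eq:ibp0}\\
\E\big[F\,(P_tV'(\Phi)-\Delta\varphi_t)(x)\big]&=\E\,DF[p_t(\cdot-x)],\label{eq:ibp1}\\
\E\big[G\,DK[\Delta\varphi_t]\big]&=\E\Big[G\int\nabla_zK\,P_{t/2}V'(\Phi)(z)\dif z-2G\,\cD K-\Gamma(G,K)\Big].\label{eq:ibp2}
\end{align}
\end{lemma}

\begin{proof}
Condition on $W$ and apply (i) to $\Phi\mapsto F(P_t(\Phi\mathbf 1_{|\cdot|\le R})+\eta_t)$. All moments of $\Phi(x)$ are bounded uniformly in $x$, so we may let $R\to\infty$. This gives \eqref{eq:ibp0}. Since $-\Delta P_tC_t=p_t-p_{2t}$, Gaussian integration by parts gives
\[
\E[F\,(-\Delta\eta_t)(x)]=\E\,DF[(p_t-p_{2t})(\cdot-x)] .
\]
Adding \eqref{eq:ibp0} with $h=p_t(\cdot-x)$ yields \eqref{eq:ibp1}. For \eqref{eq:ibp2}, apply \eqref{eq:ibp1} to $F=G\,\delta K/\delta u(x)$, integrate over $x$, and use $p_t=p_{t/2}*p_{t/2}$.
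\end{proof}

\subsection{The effective force}
The right side of \eqref{eq:ibp2} contains $V'(\Phi)$, which diverges as $\eps\to0$. Only its conditional expectation given $\varphi_t$ matters, and we approximate this by translation covariant polynomials $f^{(k)}_t(x)=f^{(k)}_t(x;u)$, $k\ge1$, solving
\begin{equation}\label{eq:pol}
\partial_tf^{(k)}(x)=\cD f^{(k)}(x)-\sum_{i+j=k}\cB\big(f^{(i)}(x),f^{(j)}\big).
\end{equation}

We describe the first two steps explicitly. Put $h_0=1$, $h_1=u$, $h_2=u^2-a_t$ and $h_3=u^3-3a_tu$. Then $(\partial_t-\cD)h_j(x)=0$, and for $i,j\ge1$
\begin{equation}\label{eq:hh}
(\partial_t-\cD)\big(h_i(x)h_j(y)\big)=-ij\,p_t(x-y)\,h_{i-1}(x)h_{j-1}(y).
\end{equation}
At first order we take $f^{(1)}_t(x)=\lambda h_3(x)$. At second order we take, with $C=C_t(x-y)$,
\begin{equation}\label{eq:f2}
f^{(2)}_t(x)=(m^2+6\lambda^2b_t)u(x)-\lambda^2\int\Big[3C\,h_2(x)h_3(y)+9C^2h_1(x)h_2(y)+6C^3\big(u(y)-u(x)\big)\Big]\dif y .
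\end{equation}
By \eqref{eq:hh} and $\partial_tC_t=p_t$, applying $\partial_t-\cD$ to \eqref{eq:f2} leaves only $-3\lambda^2h_2(x)P_th_3(x)$, which is \eqref{eq:pol} for $k=2$. On the lattice $f^{(1)}_0+f^{(2)}_0=V'$.

For $k\ge3$ we define $f^{(k)}_t$ as the integral over $[0,t]$ of the right side of \eqref{eq:pol}. Since $\cD$ lowers the degree by two, this is a recursion: upwards in $k$ and, for fixed $k$, downwards in the degree, starting from $2k+1$. All flow equations below are solved in this order.

\begin{lemma}\label{lem:force}
For every $\eps\ge0$ the polynomials $f^{(k)}_t$ are well defined and satisfy
\[
\|f^{(k)}_t(x)\|_{x,s}\lesssim s^{k-5/2}L(s)^J,
\]
with $J=0$ for $k=1$. They are linear combinations of $\lambda^i(m^2)^j$ with $i+2j=k$.
\end{lemma}

\begin{proof}
By \eqref{eq:C}, $\|h_j(x)\|_{x,s}\lesssim s^{-j/2}$, which settles $k=1$. Moreover, for every $q$,
\[
\int C_tw_0^q\lesssim s^2,\qquad\int C_t^2w_0^q\lesssim s,\qquad\int|y|\,C_t^3w_0^q\dif y\lesssim s .
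\]
In the last term of \eqref{eq:f2} we use $|u(y)-u(x)|\lesssim|y-x|s^{-3/2}w_x(y)^q\|u\|_{x,s,q}$. This settles $k=2$.

Let $k\ge3$. By induction and Lemma~\ref{lem:ops}, each homogeneous component of the integrand at time $\tau$ has norm $\lesssim\sigma^{k-9/2}L(\sigma)^J$ at scale $\sigma$. By Lemma~\ref{lem:norms}(a) the same bound holds at scale $s\ge\sigma$. As $\dif\tau=2\sigma\dif\sigma$ and $k>5/2$, the integral converges and obeys the stated bound. The dependence on $\lambda$ and $m^2$ is clear from the recursion.
\end{proof}

For $M\ge3$ let $f^{\le M}=\sum_{k\le M}f^{(k)}$. On the lattice, define the remainder
\[
\cE_t(x)=\E\big[V'(\Phi)(x)\,\big|\,\varphi_t\big]-f^{\le M}_t(x;\varphi_t).
\]

\begin{proposition}\label{prop:rem}
Let $\eps>0$ and assume \textup{(i)} and \eqref{eq:apriori}. Then for $s\le s_0$,
\[
\sup_x\|\cE_t(x)\|_{L^2}\lesssim s^{M-2},
\]
with a constant independent of $\eps$ and $s_0$.
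\end{proposition}

The following consequence is the main result of this section. We consider families $K_t$ that are integrals in $t$ of a family $\partial_tK_t$ with locally bounded norms.

\begin{theorem}\label{th:transport}
Let $\nu$ be a $\Phi^4_3$ state and $M\ge3$. Let $K_t$, $0<t<1$, be such a family of continuum polynomials, with $\|K_t\|_{X,s}\lesssim\theta(t)$. Then $t\mapsto\E K_t(\varphi_t)$ is locally absolutely continuous, and for almost every $t$
\[
\Big|\frac{\mathrm d}{\mathrm dt}\E K_t(\varphi_t)-\E\big[\partial_tK_t-\cD K_t+\cB(K_t,f^{\le M}_t)\big](\varphi_t)\Big|\lesssim s^{M-2}\theta(t).
\]
\end{theorem}

The proofs of Proposition~\ref{prop:rem} and Theorem~\ref{th:transport} are given in the next section.

\section{Proof of results in Section \ref{sec:ibp}}\label{sec:proofs}

\subsection{Uniform bound on the remainder $\cE_t$}

\begin{proof}[Proof of Proposition \ref{prop:rem}]
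Write $f=f^{\le M}$, so that $\|f_t(x)\|_{x,s}\lesssim s^{-3/2}$. Let $e(t)=\sup_x\|\cE_t(x)\|_{L^2}$. For fixed $\eps$ this is a bounded function of $t$.

\smallskip\noindent\textbf{Step 1. A rough bound.} We claim that
\begin{equation}\label{eq:rough}
\sup_z\|P_{t/2}\cE_t(z)\|_{L^4}\lesssim s^{-5/2}.
\end{equation}
The contribution of $f_t$ is $\lesssim s^{-3/2}$ by Lemma~\ref{lem:field}. If $t\le\eps^2$, then \eqref{eq:apriori} gives $\|\Phi(x)\|_{L^p}\lesssim\eps^{-1/2}$. Hence $\|V'(\Phi)(x)\|_{L^4}\lesssim\eps^{-3/2}$, which suffices.

If $t>\eps^2$, set $\zeta=t^{-1}\int_0^tP_{(t+\tau)/2}\dif W_\tau$. Then $\E[\zeta(z)\eta_t(y)]=p_{3t/2}(y-z)$ and $\E\zeta(z)^2\lesssim s^{-5}$. By \eqref{eq:ibp0} and Gaussian integration by parts, every cylinder function satisfies
\[
\E\big[G(\varphi_t)\,P_{t/2}(V'(\Phi)-\Delta\Phi)(z)\big]=\E\,DG(\varphi_t)[p_{3t/2}(\cdot-z)]=\E[G(\varphi_t)\zeta(z)] .
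\]
Therefore
\[
\E\big[P_{t/2}V'(\Phi)(z)\,\big|\,\varphi_t\big]=\E\big[\Delta P_{t/2}\Phi(z)+\zeta(z)\,\big|\,\varphi_t\big].
\]
By \eqref{eq:apriori} and \eqref{eq:heat} the right side has $L^4$ norm $\lesssim s^{-5/2}$. This proves \eqref{eq:rough}.

\smallskip\noindent\textbf{Step 2. An equation for the remainder.} Fix $T$ with $T+\eps^2\le s_0^2$ and a cylinder function $G$. For $t\le T$ let
\[
G_t(u)=\E\,G\Big(P_{T-t}u+\int_t^TP_{T-\tau/2}\dif W_\tau\Big).
\]
This is again a cylinder function, and $G_t(\varphi_t)$ is the conditional expectation of $G(\varphi_T)$ given $\Phi$ and $W|_{[0,t]}$. In particular it is a martingale. With $K_t=f_t(x)$, It\^o's formula and \eqref{eq:ibp2} give
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\E[G_tK_t]
&=\E\Big[G_t\big(\partial_tK_t+DK_t[\Delta\varphi_t]+\cD K_t\big)+\Gamma(G_t,K_t)\Big]\\
&=\E\Big[G_t\Big(\partial_tK_t-\cD K_t+\int\nabla_zK_t\,P_{t/2}V'(\Phi)(z)\dif z\Big)\Big].
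\end{align*}
All factors other than $V'(\Phi)$ are functions of $\varphi_t$. So we may replace $V'(\Phi)$ by $f_t(\varphi_t)+\cE_t$, and then $G_t(\varphi_t)$ by $G(\varphi_T)$. We integrate over $[0,T]$ and use $f_0=V'$ to obtain
\begin{equation}\label{eq:remeq}
-\E[G(\varphi_T)\cE_T(x)]=\int_0^T\E\Big[G(\varphi_T)\Big(H_t(x)+\int\nabla_zf_t(x)\,P_{t/2}\cE_t(z)\dif z\Big)\Big]\dif t .
\end{equation}
Here, by \eqref{eq:pol},
\[
H_t(x)=\sum_{\substack{i,j\le M\\ i+j>M}}\cB\big(f^{(i)}_t(x),f^{(j)}_t\big).
\]
By Lemmas~\ref{lem:force}, \ref{lem:ops} and \ref{lem:field}, $\|H_t(x)\|_{L^2}\lesssim s^{M-7/2}L(s)^J\lesssim s^{M-4}$.

\smallskip\noindent\textbf{Step 3. Closing the estimate.} By Lemmas~\ref{lem:ops} and \ref{lem:field}, the random variable
\[
\Xi=s^4w_x(z)^4\,|\nabla_zf_t(x;\varphi_t)|
\]
has moments of all orders, bounded uniformly in $x$, $z$ and $t$. Hence $\|\Xi\mathbf 1_{\Xi>s^{-1/2}}\|_{L^4}\lesssim s^{j}$ for every $j$. Splitting according to the size of $\Xi$ and using \eqref{eq:rough} on the exceptional event,
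\[
\|\Xi\,P_{t/2}\cE_t(z)\|_{L^2}\le s^{-1/2}e(t)+Cs^{M}.
\]
Also $\int s^{-4}w_x(z)^{-4}\dif z\lesssim s^{-1}$. The variables $G(\varphi_T)$ are dense among the square integrable functions of $\varphi_T$, so \eqref{eq:remeq} implies
\[
e(T)\le C\int_0^T\big(s^{M-4}+s^{-3/2}e(t)\big)\dif t .
\]
Since $\int_0^1s^{-3/2}\dif t\le4$, Gronwall's inequality gives $e(T)\lesssim(T+\eps^2)^{(M-2)/2}$.
\end{proof}

\subsection{The a priori bound for periodic states}
We use two classical inequalities for the $\Phi^4$ measure on an even torus. The first is Gaussian domination \cite{FSS76}: if $\int g=0$, then
\[
\E e^{\Phi(g)}\le\exp\Big(\frac12\int g\,(-\Delta)^{-1}g\Big).
\]
The second is Newman's inequality \cite{New75}, which applies by the Lee--Yang theorem of \cite{SG73}: if $g\ge0$, then
\[
\E\,\Phi(g)^{2p}\le\frac{(2p)!}{2^pp!}\big(\E\,\Phi(g)^2\big)^p .
\]

\begin{proof}[Proof of Proposition \ref{prop:periodic}]
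Fix $\eps$. On a torus, apply (i) with $F=\Phi(x)^{2p-1}$. Translation invariance and H\"older's inequality give $\E[\Phi(x)^{2p-1}(-\Delta\Phi)(x)]\ge0$. It follows that all moments of $\Phi(x)$ are bounded uniformly in the volume. Thus periodic states exist, and they inherit (i) and the two inequalities above. These extend to rapidly decreasing $g$ by approximation.

Let $Z=\Phi(p_1)$ and $\Theta=\|Z\|_{L^2}<\infty$. The discrete Sobolev inequality gives $\int g(-\Delta)^{-1}g\lesssim\|g\|_{6/5}^2$, uniformly in $\eps$. We apply Gaussian domination to $g-p_1\int g$ and Newman's inequality to $p_1$:
\begin{equation}\label{eq:zero}
\Big\|\Phi(g)-Z\int g\Big\|_{L^p}\le C_p\Big(\|g\|_{6/5}+\Big|\int g\Big|\Big),\qquad\|Z\|_{L^p}\le C_p\Theta .
\end{equation}
So (ii) follows once $\Theta$ is bounded uniformly in $\eps$.

Let $\varrho\ge1$ be a constant to be chosen, and assume $\Theta^2\ge\varrho$. Below, $C$ does not depend on $\varrho$. Choose $t\in[0,1]$ so that $s=\max(\eps,\varrho\Theta^{-2})$. Then $s^{-1/2}\le\varrho^{-1/2}\Theta$. By \eqref{eq:zero},
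\begin{equation}\label{eq:zero2}
\|\varphi_t(x)-Z\|_{L^p}\le C_ps^{-1/2},\qquad\|\varphi_t(p_1)-Z\|_{L^p}+\|\varphi_t(\Delta p_1)\|_{L^p}\le C_p .
\end{equation}
Together with $a_t\lesssim s^{-1}$ this gives $\|f^{(1)}_t(x;\varphi_t)-\lambda Z^3\|_{L^2}\le C\varrho^{-1/2}\Theta^3$. We claim that
\begin{equation}\label{eq:zero3}
\big\|\E[V'(\Phi)(x)\,|\,\varphi_t]-f^{(1)}_t(x;\varphi_t)\big\|_{L^2}\le C_\varrho\Theta^2 .
\end{equation}
If $t=0$, the difference is $(m^2+6\lambda^2b_0)\Phi(x)$, whose norm is $\lesssim L(\eps)\Theta\lesssim\eps^{-1/2}\Theta\le\Theta^2$. If $t>0$, then $\Theta=\varrho^{1/2}s^{-1/2}$, so \eqref{eq:zero} implies \eqref{eq:apriori} with $s_0=s$ and constants $N_p$ depending only on $p$ and $\varrho$. The difference is then $f^{(2)}_t+f^{(3)}_t+\cE_t$, with $M=3$. By Lemmas~\ref{lem:force} and \ref{lem:field} and Proposition~\ref{prop:rem}, its norm is at most $C_\varrho s^{-1}\le C_\varrho\Theta^2$. This proves \eqref{eq:zero3}.

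Now take $F(u)=u(p_1)$ in \eqref{eq:ibp1} and integrate against $p_1(x)$:
\[
\E\big[\varphi_t(p_1)\,V'(\Phi)(p_{1+t})\big]=\E\big[\varphi_t(p_1)\varphi_t(\Delta p_1)\big]+p_{2+t}(0)\le C\Theta .
\]
On the left we may condition $V'(\Phi)$ on $\varphi_t$. Using \eqref{eq:zero2}, \eqref{eq:zero3} and $\E Z^4\ge\Theta^4$, we obtain
\[
\lambda\Theta^4\le C\varrho^{-1/2}\Theta^4+C_\varrho\Theta^3 .
\]
Choosing $\varrho$ large bounds $\Theta$, and (ii) follows. Finally, (ii) makes the characteristic functionals equicontinuous on $\mathcal S(\R^3)$, which gives tightness in $\mathcal S'(\R^3)$.
\end{proof}

\subsection{Convergence as $\eps\to0$}
In this subsection lattice objects carry a superscript $\eps$. For a continuum test function $u$, we write $u^\eps\to u$ if $\sup_\eps\|u^\eps\|_{0,1,q}<\infty$ for some $q$ and $u^\eps(y_\eps)\to u(y)$ whenever $y_\eps\to y$. For example, $p^\eps_\tau(\cdot-z_\eps)\to p_\tau(\cdot-z)$ if $\tau>0$ and $z_\eps\to z$. Lattice sums are read as integrals of piecewise constant functions.

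\begin{proof}[Proof of Theorem \ref{th:transport}]
\textbf{Step 1. The force.} If $t>0$, $x_\eps\to x$ and $u_i^\eps\to u_i$, then the multilinear components of the force converge:
\begin{equation}\label{eq:fconv}
f^{\eps,(k)}_{t,n}(x_\eps;u_1^\eps,\dots,u_n^\eps)\to f^{(k)}_{t,n}(x;u_1,\dots,u_n).
\end{equation}
Indeed, \eqref{eq:heat} and dominated convergence give $a^\eps_t\to a_t$, $b_t^\eps\to b_t$, and $C^\eps_t(y_\eps)\to C_t(y)$ for $y\neq0$. The integrands in \eqref{eq:f2} are dominated by $|x-y|^{-2}$ times a rapidly decreasing function. This proves \eqref{eq:fconv} for $k\le2$.

For $k\ge3$ we follow the recursion. The integrands defining $\cD$ and $\cB$ at a time $\tau>0$ involve only earlier components, evaluated on the $u_i^\eps$ and on heat kernels. They converge by induction, and they are dominated in the space variables by the proof of Lemma~\ref{lem:ops}. The time integrand is dominated by a multiple of $\tau^{-7/8}$, by the proof of Lemma~\ref{lem:force}. So \eqref{eq:fconv} holds for all $k$.

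\smallskip\noindent\textbf{Step 2. The field.} Fix $t\in(0,1)$. For $y_\eps\to y$, the function $p_t^\eps(\cdot-y_\eps)-p_t(\cdot-y)$ tends to zero in the lattice $L^1$ and $L^{6/5}$ norms. The covariance of $\eta_t^\eps$ also converges. By (ii) and (iii), the finite dimensional distributions of $\varphi_t^\eps$ converge to those of $\varphi_t$. By Lemma~\ref{lem:field}, the multilinear interpolations of $\varphi_t^\eps$ are tight in $C(\R^3)$, and the norms $\|\varphi^\eps_t\|_{0,1,4}$ have bounded moments. By Skorokhod's theorem we may assume, along a subsequence, that $\varphi_t^\eps\to\varphi_t$ almost surely in the sense above.

\smallskip\noindent\textbf{Step 3. The Dyson--Schwinger inequality.} On the lattice, \eqref{eq:ibp2} with $G=1$ and Proposition~\ref{prop:rem} give, for every polynomial $K$,
\begin{equation}\label{eq:dsineq}
\Big|\E\big[DK[\Delta\varphi_t]+2\cD K-\cB(K,f_t^{\le M})\big]\Big|\le Cs^{M-2}\int\|\nabla_zK(\varphi_t)\|_{L^2}\dif z ,
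\end{equation}
where $C$ does not depend on $K$ or $\eps$. We claim that \eqref{eq:dsineq} also holds in the continuum.

Let $K$ be a continuum polynomial and let $\chi_\delta$ be a smooth compactly supported mollifier. Put $I^\eps u=\eps^3\sum_x\chi_\delta(\cdot-x)u(x)$. For fixed $\delta$, the lattice polynomials $K\circ I^\eps$ have norms bounded uniformly in $\eps$. If $u^\eps\to u$, then $I^\eps u^\eps\to\chi_\delta*u$ and $I^\eps\Delta u^\eps\to\chi_\delta*\Delta u$ in $\|\cdot\|_{0,1,q}$, for every $\kappa$ and all large $q$.

Apply \eqref{eq:dsineq} to $K\circ I^\eps$. By Steps 1 and 2, each integrand converges almost surely. Lemmas~\ref{lem:ops} and \ref{lem:field} provide domination in $z$ and uniform integrability. We obtain \eqref{eq:dsineq} for $u\mapsto K(\chi_\delta*u)$. Letting $\delta\to0$ by dominated convergence proves the claim.

\smallskip\noindent\textbf{Step 4. Conclusion.} On compact subintervals of $(0,1)$, $\varphi$ is a semimartingale in a polynomially weighted Sobolev space on which the $K_t$ are continuous. It\^o's formula gives
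\[
\frac{\mathrm d}{\mathrm dt}\E K_t(\varphi_t)=\E\big[\partial_tK_t+DK_t[\Delta\varphi_t]+\cD K_t\big].
\]
We insert \eqref{eq:dsineq}. By Lemmas~\ref{lem:ops} and \ref{lem:field} its right side is $\lesssim s^{M-3/2}\theta(t)$, which proves the theorem.
\end{proof}

\section{Composite fields and the short distance expansion}\label{sec:ope}

From now on $\eps=0$, so $s=\sqrt t$. We work with formal series $K=\sum_{k\ge0}\omega^kK^{(k)}$ of families of polynomials, and write $K^{\le M}=\sum_{k\le M}K^{(k)}$. With $f=\sum_{k\ge1}\omega^kf^{(k)}$, define
\[
\cL K=\partial_tK-\cD K+\cB(K,f).
\]
We call $K$ a \emph{solution} if $\cL K=0$. For products,
\begin{equation}\label{eq:leibniz}
\cL(KK')=K\,\cL K'+K'\,\cL K-\Gamma(K,K').
\end{equation}

Put $u_r(y)=r^{-1/2}u(y/r)$, so that $\|u_r\|_{rX,rs,q}=\|u\|_{X,s,q}$. A family $K_t(X;u)$, possibly independent of some of its arguments, has \emph{scaling degree} $a$ if
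\begin{equation}\label{eq:scaling}
K_{r^2t}(rX;u_r)=r^a\sum_{j=0}^J(\log r)^jK^{[j]}_t(X;u)\qquad\text{for all }r>0 .
\end{equation}
By Lagrange interpolation, each $K^{[j]}$ is a fixed linear combination of the left sides at $r=1,e,\dots,e^J$. Hence the $K^{[j]}$ inherit bounds, integrability and limits from $K$.

Changes of variables give the following rules. Scaling degrees add under products. The operations $\cD$ and $\Gamma$ lower the total by $2$, and $\cB$ raises it by $\frac12$. Convergent integrals $\int_0^t\dif\tau$ and $\int_t^\infty\dif\tau$ raise it by $2$. The monomial $\fm_\beta$ has scaling degree $-d(\beta)$, and the Taylor coefficient $\pi_\beta$ of Appendix~\ref{app} raises the scaling degree by $d(\beta)$. Since $a_t$ is a multiple of $t^{-1/2}$ and $b_t$ is a multiple of $\log t$, it follows that $f^{(k)}$ has scaling degree $k-\frac52$.

\subsection{Composite fields}
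A \emph{local field of dimension $d\ge0$} is a solution $A$ such that $A^{(k)}$ has scaling degree $k-d$ and
\[
\|A^{(k)}_t\|_{0,s}\lesssim s^{k-d}L(s)^J\qquad\text{for all }t>0 .
\]
Its translate $A(x)$, given by $u\mapsto A(u(x+\cdot))$, is again a solution. The derivative of $A(x)$ in a coordinate of $x$ is the translate of a local field of dimension $d+1$.

\begin{lemma}\label{lem:local}
For each label $\alpha$ there is a local field $[\alpha]$ of dimension $d(\alpha)$ such that $[\alpha]^{(0)}_t$ equals $\fm_\alpha$ plus terms of lower degree. Each $[\alpha]^{(k)}$ is a linear combination of $\lambda^i(m^2)^j$ with $i+2j=k$. Moreover $[\Phi]^{(0)}_t(u)=u(0)$.
\end{lemma}

\begin{proof}
Let $\fm_\alpha$ have degree $l$. We take it as the top component of $[\alpha]^{(0)}$, and we take $[\alpha]^{(k)}$ of degree at most $l+2k$. Any other homogeneous component $K$ of $[\alpha]^{(k)}$ must solve $\partial_tK=g$, where $g$ is built from components that come earlier in the recursion. Put $D=d(\alpha)-k$. By induction and Lemmas~\ref{lem:force} and \ref{lem:ops}, $g$ has scaling degree $-D-2$ and $\|g_t\|_{0,s}\lesssim s^{-D-2}L(s)^J$. With $\pi_\beta$ and $\Pi_D$ as in Appendix~\ref{app}, define
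\[
K_t=\int_0^t(1-\Pi_D)g_\tau\dif\tau-\sum_{d(\beta)<D}\fm_\beta\int_t^\infty\pi_\beta g_\tau\dif\tau+\sum_{d(\beta)=D}\fm_\beta\int_1^t\pi_\beta g_\tau\dif\tau .
\]
By Lemma~\ref{lem:taylor}, the first term has norm
\[
\lesssim\int_0^s(\sigma/s)^{D+1/2}\sigma^{-D-1}L(\sigma)^J\dif\sigma\lesssim s^{-D}L(s)^J .
\]
Since $|\pi_\beta g_\tau|\lesssim\sigma^{d(\beta)-D-2}L(\sigma)^J$, the second term converges and obeys the same bound. In the third term, $\pi_\beta g_\tau$ has scaling degree $-2$, so it is $\tau^{-1}$ times a polynomial in $\log\tau$. Its integral is therefore a polynomial in $\log t$. Thus $K$ has scaling degree $-D$ and the required bound. The last two assertions follow from the recursion.
\end{proof}

The next lemma passes from formal series to the measure.

\begin{lemma}\label{lem:limit}
Let $\nu$ be a $\Phi^4_3$ state, $\theta>0$ and $b\ge0$. Suppose that for $0<s<1$ and all $k,j$,
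\[
\|K^{(k)}_t\|_{X,s}\lesssim\theta s^{k-b},\qquad\|(\cL K)^{(k)}_t\|_{X,s}\lesssim\theta s^{j}.
\]
Then for $M\ge b+3$ the limit $\langle K\rangle=\lim_{t\to0}\E K_t^{\le M}(\varphi_t)$ exists and does not depend on $M$, and
\[
\big|\langle K\rangle-\E K^{\le M}_t(\varphi_t)\big|\lesssim\theta s^{M-b}.
\]
\end{lemma}

\begin{proof}
We have
\[
(\partial_t-\cD)K^{\le M}+\cB(K^{\le M},f^{\le M})=(\cL K)^{\le M}+\sum_{\substack{i,j\le M\\ i+j>M}}\cB(K^{(i)},f^{(j)}).
\]
By Lemmas~\ref{lem:force} and \ref{lem:ops} the right side has norm $\lesssim\theta s^{M-b-2}$. Theorem~\ref{th:transport} and Lemma~\ref{lem:field} then give
\[
\Big|\frac{\mathrm d}{\mathrm dt}\E K_t^{\le M}(\varphi_t)\Big|\lesssim\theta s^{M-b-2},
\]
which we integrate from $0$. The limit does not depend on $M$ because $K^{(k)}_t(\varphi_t)\to0$ in $L^1$ for $k>b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fields}]
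Let $A_1,\dots,A_n$ be local fields of total dimension $d$, and let $U=\prod_iA_i(x_i)$. By \eqref{eq:leibniz},
\begin{equation}\label{eq:cross}
\cL U=-\sum_{i<j}\Gamma\big(A_i(x_i),A_j(x_j)\big)\prod_{l\ne i,j}A_l(x_l).
\end{equation}
The points are distinct, so by Lemma~\ref{lem:ops} each coefficient of \eqref{eq:cross} is smaller than any power of $s$ as $s\to0$. Also $\|U_t^{(k)}\|_{X,s}\lesssim s^{k-d-1}$ for $s<1$. Lemma~\ref{lem:limit} therefore defines $\langle U\rangle$, with convergence locally uniform in $X$. Truncating each factor at order $M$, as in \eqref{eq:fields}, only adds terms of total order above $M$, and these tend to zero.

Derivatives of $U$ in the points are products of local fields, so their expectations also converge locally uniformly when $M$ is large. Hence $\langle U\rangle$ is smooth.

Finally, for $k\ge1$ we have $\|[\Phi]_t^{(k)}(x;\varphi_t)\|_{L^p}\lesssim s^{k-1/2}L(s)^J\to0$. For $h\in C_c^\infty$ we have $\varphi_t(h)\to\Phi(h)$ in $L^p$, by \eqref{eq:apriori} and $\E\eta_t(h)^2\le t\|h\|_2^2$. Integrating \eqref{eq:fields} against functions $h_1,\dots,h_n$ with disjoint supports thus gives $\E\prod_i\Phi(h_i)$ when all labels equal $\Phi$.
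\end{proof}

\subsection{Expansion of a product}
Fix the labels of Theorem~\ref{th:ope} and let $U(X)=\prod_i[\alpha_i](x_i)$. Let $\cK$ be any compact set of configurations of distinct points. We first correct $U$ to a solution. Define $N(X)$ by $\cL N=-\cL U$, integrating each component from $t=0$ with zero initial value. By \eqref{eq:cross}, Lemma~\ref{lem:ops}, Lemma~\ref{lem:norms}(a) and induction, this defines $N_t$ for all $t>0$, and
\begin{equation}\label{eq:N}
\|N^{(k)}_t(X)\|_{X,s}\lesssim s^j\qquad\text{for every $j$, for $X\in\cK$ and bounded $s$}.
\end{equation}
Then $Q=U+N$ is a solution, and $Q^{(k)}$ has scaling degree $k-d$. The following lemma expands $Q$ for large $t$.

\begin{lemma}\label{lem:expand}
There are functions $\cC^{(k)}_\beta(X)$, smooth and satisfying \textup{(a)} and \textup{(b)} of Theorem~\ref{th:ope}, with the following property. For every $D\in\frac12\Z$ with $D\ge-\frac12$, the solution
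\[
R_D(X)=Q(X)-\sum_{j+d(\beta)\le D}\omega^j\,\cC^{(j)}_\beta(X)\,[\beta]
\]
satisfies, for all $k$, $X\in\cK$ and $s\ge1$,
\begin{equation}\label{eq:R}
\|R^{(k)}_{D,t}(X)\|_{0,s}\lesssim s^{k-D-1/2}L(s)^J .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $D$ in steps of $\frac12$. Start from $R=R_{D-1/2}$, or from $R=Q$ if $D=-\frac12$. For $D\ge0$ the induction hypothesis reads
\begin{equation}\label{eq:old}
\|R^{(k)}_t\|_{0,s}\lesssim s^{k-D}L(s)^J .
\end{equation}
We improve the components of $R$ one at a time, upwards in $k$ and downwards in the degree. Along the way we subtract the terms with $j+d(\beta)=D$. Each such term is a solution satisfying \eqref{eq:old}, so \eqref{eq:old} remains true.

Let $K$ be the component of order $k$ and degree $n$, and suppose that all earlier components satisfy \eqref{eq:R}. Put $D'=D-k$. Then $\partial_tK=g$, where $\|g_t\|_{0,s}\lesssim s^{-D'-5/2}L(s)^J$ by Lemmas~\ref{lem:force} and \ref{lem:ops}. We write $K_t=K_1+\int_1^tg_\tau\dif\tau$ and apply Lemma~\ref{lem:taylor}:
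\[
\|(1-\Pi_{D'})K_t\|_{0,s}\lesssim s^{-D'-\frac12}+\int_1^s(\sigma/s)^{D'+\frac12}\sigma^{-D'-\frac32}L(\sigma)^J\dif\sigma\lesssim s^{-D'-\frac12}L(s)^{J+1}.
\]
If $D'<0$, then $\Pi_{D'}=0$ and this component is done.

Otherwise let $\fm_\beta$ have degree $n$ and $d(\beta)\le D'$. Since $|\pi_\beta g_t|\lesssim s^{d(\beta)-D'-5/2}L(s)^J$, the limit $\rho_\beta=\lim_{t\to\infty}\pi_\beta K_t$ exists, and
\[
|\pi_\beta K_t-\rho_\beta|\lesssim s^{d(\beta)-D'-1/2}L(s)^J .
\]
If $d(\beta)<D'$, then $\rho_\beta=0$ by \eqref{eq:old}. If $d(\beta)=D'$, we define $\cC^{(k)}_\beta=\rho_\beta$ and subtract $\omega^k\rho_\beta[\beta]$ from $R$. This leaves the earlier components unchanged and replaces $K$ by $K-\rho_\beta\fm_\beta$. After these subtractions all the limits vanish, so $\Pi_{D'}K$ also obeys \eqref{eq:R}. This completes the induction.

By the same induction, $\pi_\beta K$ has scaling degree $k+d(\beta)-d$. So does its limit, which is (b). The construction makes no reference to the state and is linear in $Q$, which gives (a). A derivative of $Q(X)$ in $X$ is the solution associated with a product of differentiated local fields. The argument applies to it with locally uniform convergence, so the limits $\cC_\beta^{(k)}$ are smooth.
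\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ope}]
It remains to prove (c). Let $X\in\cK$ and let $r$ be small.

\smallskip\noindent\textbf{Step 1. Rescaling.} The family $R_D^{(k)}$ has scaling degree $k-d$. By \eqref{eq:scaling} and \eqref{eq:R}, for $r\le s<1$,
\begin{equation}\label{eq:Rr}
\|R^{(k)}_{D,t}(rX)\|_{0,s}\lesssim r^{-d}s^k(r/s)^{D+1/2}L(r)^J .
\end{equation}
The case $D=-\frac12$ bounds $Q$ in this range. For $s\le r$, \eqref{eq:scaling} and \eqref{eq:N} give $\|N^{(k)}_t(rX)\|_{rX,s}\lesssim r^{k-d}(s/r)^jL(r)^J$ for every $j$. Also $\|U^{(k)}_t(rX)\|_{rX,s}\lesssim s^{k-d}L(s)^J$. Combining the two ranges and using Lemma~\ref{lem:norms}(b),
\begin{equation}\label{eq:Qr}
\|Q^{(k)}_t(rX)\|_{rX,s}\lesssim r^{-d-1}s^{k-d-1}\qquad\text{for all }s<1 .
\end{equation}

\smallskip\noindent\textbf{Step 2. Moving to the scale $\sqrt r$.} Regard $B$ as a formal series, of total dimension $d'$, and let $K=Q(rX)B$. By \eqref{eq:leibniz},
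\[
\cL K=Q(rX)\,\cL B-\Gamma(Q(rX),B).
\]
The points $y_j$ stay at positive distance from each other and from $rX$. By \eqref{eq:Qr}, \eqref{eq:cross} and Lemma~\ref{lem:ops}, the hypotheses of Lemma~\ref{lem:limit} hold uniformly in $r$, with $\theta=r^{-d-1}$ and $b=d+d'+2$. For fixed $r$, $N_t$ vanishes faster than any power as $t\to0$. Hence $\langle K\rangle=\langle U(rX)B\rangle$, which is the left side of \eqref{eq:ope}. We choose $t=r$, so that $s=\sqrt r$, and obtain
\begin{equation}\label{eq:move}
\langle U(rX)B\rangle=\E\big(Q(rX)B\big)^{\le M}_t(\varphi_t)+O\big(r^{-d-1+(M-b)/2}\big).
\end{equation}

\smallskip\noindent\textbf{Step 3. Expanding at the scale $\sqrt r$.} Take $\bar D\ge D$ and insert in \eqref{eq:move}
\[
Q(rX)=R_{\bar D}(rX)+\sum_{j+d(\beta)\le\bar D}\omega^j\cC^{(j)}_\beta(rX)[\beta].
\]
By \eqref{eq:Rr} and Lemma~\ref{lem:field}, the contribution of $R_{\bar D}$ is $O(r^{-d-1+(\bar D-d'-1)/2})$. For each of the other terms and for large $M$, Lemma~\ref{lem:limit} gives
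\[
\E\big(\omega^j[\beta]B\big)^{\le M}_t(\varphi_t)=\E\big([\beta]B\big)^{\le M-j}_t(\varphi_t)=\langle[\beta](0)B\rangle+O\big(r^{(M-\bar D-d'-1)/2}\big).
\]
Moreover $|\cC^{(j)}_\beta(rX)|\lesssim r^{-d-1}$ by (b). We choose first $\bar D$ and then $M$ so large that all the errors are $O(r^{D+1-d})$. Then
\[
\langle U(rX)B\rangle=\sum_{j+d(\beta)\le\bar D}\cC^{(j)}_\beta(rX)\,\langle[\beta](0)B\rangle+O(r^{D+1-d}).
\]
By (b), the finitely many terms with $j+d(\beta)>D$ are $O(r^{D+1/2-d}|\log r|^J)$. This proves \eqref{eq:ope}. All constants are locally uniform in $X$ and the $y_j$.
\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:expand} is an algorithm for the coefficients. For example, for the product $\Phi(x_1)\Phi(x_2)$ one finds $Q_t^{(0)}=u(x_1)u(x_2)+C_t(x_1-x_2)$. The leading coefficient is therefore $\cC^{(0)}_\emptyset=\lim_{t\to\infty}C_t(x_1-x_2)=1/(4\pi|x_1-x_2|)$.
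\end{remark}

\appendix
\section{Weighted spaces of polynomials}\label{app}

We collect the properties of the norms of Section~\ref{sec:est}. Here $\bar n$ bounds the degree of $K$.

\begin{lemma}\label{lem:norms}
We have $\|KK'\|_{X,s,q}\le\|K\|_{X,s,q}\|K'\|_{X,s,q}$, and the following hold.
\begin{enumerate}
\item[(a)] If $\sigma\le s$, then $\|K\|_{X,s,q}\le\|K\|_{X,\sigma,q}$.
\item[(b)] $\|K\|_{X',s,q}\le\big(\max_{x\in X}w_{X'}(x)\big)^{q\bar n}\|K\|_{X,s,q}$. The factor is $1$ if $X\subset X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The product bound holds because symmetrization does not increase the norm of a form. Part (a) follows from $\|u\|_{X,\sigma,q}\le\|u\|_{X,s,q}$. Part (b) follows from $w_{X'}(y)\le w_X(y)\max_{x\in X}w_{X'}(x)$.
\end{proof}

\begin{lemma}\label{lem:ops}
Suppose that $\|K\|_{X,s}\lesssim\theta$, $\|K'\|_{X',s}\lesssim\theta'$, and $\|f(z)\|_{z,s}\lesssim\theta''$ for all $z$. Then for every $j$,
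\begin{gather*}
\|\nabla_zK\|_{X,s}\lesssim s^{-5/2}w_X(z)^{-j}\theta,\qquad\|\cD K\|_{X,s}\lesssim s^{-2}\theta,\qquad\|\cB(K,f)\|_{X,s}\lesssim s^{1/2}\theta\theta'',\\
\|\Gamma(K,K')\|_{X\cup X',s}\lesssim s^{-2}\big(1+\operatorname{dist}(X,X')/s\big)^{-j}\theta\theta' .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:heat} and $w_X(z)\le w_X(y)w_z(y)$,
\[
\|p_{t/2}(\cdot-z)\|_{X,s,j}\lesssim s^{-5/2}w_X(z)^{-j}.
\]
Using the norm of $K$ with weight $\max(q,j)$ gives the first bound. The second follows by applying it twice, since $\int w_X^{-4}\lesssim s^3$. By Lemma~\ref{lem:norms}(b) and \eqref{eq:heat}, $\|P_{t/2}f(z)\|_{X,s,q}$ is at most $\theta''$ times a constant times a power of $w_X(z)$. The first bound with $j$ large then gives the third. For the last one we also use $w_X(z)w_{X'}(z)\ge1+\operatorname{dist}(X,X')/s$.
\end{proof}

Now let $\eps=0$. For a label $\beta=\{\gamma_1,\dots,\gamma_n\}$, define
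\[
\pi_\beta K=c_\beta K_n(y^{\gamma_1},\dots,y^{\gamma_n}),
\]
where the constant $c_\beta$ is chosen so that $\pi_\beta\fm_\beta=1$. Then $\pi_\beta\fm_{\beta'}=0$ for $\beta'\ne\beta$. For $D\in\frac12\Z$ put
\[
\Pi_DK=\sum_{d(\beta)\le D}(\pi_\beta K)\,\fm_\beta ,
\]
so that $\Pi_D=0$ for $D<0$.

\begin{lemma}\label{lem:taylor}
We have $\|\fm_\beta\|_{0,s}\lesssim s^{-d(\beta)}$. If $\|K\|_{0,\sigma}\lesssim\theta$, then $|\pi_\beta K|\lesssim\sigma^{d(\beta)}\theta$, and for $s\ge\sigma$
\[
\|(1-\Pi_D)K\|_{0,s}\lesssim(\sigma/s)^{D+1/2}\theta .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from the definitions, since $\|y^\gamma\|_{0,\sigma,q}\lesssim\sigma^{1/2+|\gamma|}$ for $q\ge|\gamma|$. For $D<0$ the last bound follows from Lemma~\ref{lem:norms}(a).

Let $D\ge0$ and $\tilde K=(1-\Pi_D)K$. Then $\|\tilde K\|_{0,\sigma}\lesssim\theta$, and $\tilde K_n$ vanishes on every list of monomials whose label has dimension at most $D$. Fix an integer $j>D$ and take $\kappa\ge j$. If $\|u\|_{0,s,q}\le1$, Taylor's formula gives $u=\sum_{|\gamma|<j}c_\gamma y^\gamma+v$ with
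\[
\|c_\gamma y^\gamma\|_{0,\sigma,q+j}\lesssim(\sigma/s)^{1/2+|\gamma|},\qquad\|v\|_{0,\sigma,q+j}\lesssim(\sigma/s)^{1/2+j}.
\]
Expand each argument of $\tilde K_n$ in this way. Every nonzero term either contains a remainder $v$, or consists of monomials of total dimension at least $D+\frac12$. In both cases it is $\lesssim(\sigma/s)^{D+1/2}\theta$.
\end{proof}

\end{document}
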